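# Residual finiteness and virtual poly-freeness of the affine Artin groups of classical type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the affine Artin group of type $\widetilde D_n$ is residually finite and virtually poly-free, and that it satisfies the Farrell–Jones conjecture. We also prove that the affine Artin group of type $\widetilde B_n$ is linear. It follows that all four infinite families of affine Artin groups are residually finite. The proofs represent each fork of the Coxeter diagram by a pole of order two, and then let the poles move.

## 1. Introduction

Write $A(\mathsf X)$ for the Artin group of type $\mathsf X$, and $\mathrm{Br}_n$ for the braid group on $n$ strands. A group is *poly-free* if it has a finite subnormal series with free quotients, of any rank. It is *normally poly-free* if the terms can be taken normal in the whole group. It is *residually 2* if every non-trivial element survives in some quotient that is a finite 2-group.

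### Previous results

**Residual finiteness.** Spherical Artin groups are linear, and hence residually finite, by work of Bigelow, Krammer, Cohen–Wales and Digne [Bi, Kr, CW, Di]. The affine groups of types $\widetilde A_n$ and $\widetilde C_n$ embed in braid groups (see [Al]), so they are linear too. Residual finiteness in type $\widetilde G_2$ follows from work of Squier [Sq].

In October 2026, Hughes, Ng, Ragosta, Scherich and Verberne wrote that "it appears to be unknown if every affine Artin group is linear or even residually finite" [HNRSV]. The infinite families left open are $\widetilde B_n$ and $\widetilde D_n$, whose diagrams have forks.

**Poly-freeness.** Bestvina asked whether Artin groups are virtually poly-free [Be, Question 2]. This was claimed for the four affine families in [R2], but Flechsig found an error in the proof [Fl]. Types $\widetilde A_n$ and $\widetilde C_n$ follow from the embeddings above. Li and Roushon then settled type $\widetilde B_n$ [LR], leaving type $\widetilde D_n$ open.

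**The Farrell–Jones conjecture.** This is known in types $\widetilde A_n$, $\widetilde B_n$ and $\widetilde C_n$ [R1, LR]. Those results do not cover $\widetilde D_n$.

### New results

**Theorem A.** *For $n\ge4$, the group $A(\widetilde D_n)$ has a residually 2 subgroup of finite index. In particular it is residually finite.*

**Theorem B.** *For $n\ge 4$, the group $A=A(\widetilde D_n)$ has normal subgroups $1=A_0\le A_1\le A_2\le A_3$ such that each $A_i/A_{i-1}$ is free and $A/A_3$ embeds in $\mathrm{Br}_n$. Consequently:*

1. *$A$ is virtually normally poly-free;*
2. *$A$ satisfies the $K$- and $L$-theoretic Farrell–Jones conjecture with coefficients in additive categories and with finite wreath products;*
3. *$A$ is left-orderable.*

**Theorem C.** *For $n\ge3$, the group $A(\widetilde B_n)$ embeds in $A(D_{n+2})$. In particular it is linear and residually finite.*

Finitely generated residually finite groups are Hopfian. Together with the earlier results, we obtain the following.

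**Corollary D.** *Every irreducible affine Artin group whose type is not $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$ or $\widetilde F_4$ is residually finite and Hopfian.*

We do not settle these four exceptional groups, nor the linearity of $A(\widetilde D_n)$.

### Method

Cohen, Gijsbers and Wales [CGW], following Allcock [Al], represent the fork of the diagram $D_n$ by a *pole of order two*: a strand that winds twice around the pole can be pulled off it. The diagram $\widetilde D_n$ needs two such poles.

This relation is symmetric in the strand and the pole. We therefore hold the $n$ strands still and let the poles move. A pole then travels on the double cover of the plane branched at the strands, which is a hyperelliptic curve $C$. For one pole, this is the idea behind Brieskorn's fibration in type $D_n$ [Br2]; see also [CP]. For two poles, it reduces our problems to the space $X$ of pairs of points of $C$ that are neither equal nor exchanged by the hyperelliptic involution (§2).

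The space $X$ is obtained from the ordinary two-point configuration space $M$ of $C$ by removing the fixed set of an involution. We prove two facts about it.

* The kernel of $\pi_1X\to\pi_1M$ is free (§3). The proof is Morse theory on a non-positively curved branched cover, in the spirit of [BB, ACT].
* The group $\pi_1X$ is residually 2 (§4). The proof applies Smith theory to a tower of covers (compare [Pa]), followed by a lifting argument modelled on Stallings' theorem on central series [St].

## 2. Moving the poles

Throughout, $n\geq 3$. Let $\mathrm{Poly}_n$ be the space of monic complex polynomials of degree $n$ with distinct roots. It is aspherical, with fundamental group $\mathrm{Br}_n$.

We use the following theorem of Brieskorn, Nguyen Viet Dung and van der Lek [Br1, Ng, vdL]. Let $W$ be an irreducible finite or affine Weyl group acting on $\mathbb R^n$. Then $W$ acts freely on the complement in $\mathbb C^n$ of its complexified reflecting hyperplanes, and the fundamental group of the quotient is the Artin group of $W$.

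The next lemma is an algebraic form of the pole pictures. Each square root in it corresponds to a pole of order two.

**Lemma 2.1.** *With $f$ ranging over $\mathrm{Poly}_n$ and $y_0,y_1$ over $\mathbb C$,*
$$
\begin{aligned}
A(D_n)&\cong\pi_1\{(f,y_0): y_0^2=f(0)\},\\
A(\widetilde B_n)&\cong\pi_1\{(f,y_1): f(0)\ne0,\ y_1^2=f(1)\},\\
A(\widetilde D_n)&\cong\pi_1\{(f,y_0,y_1): y_0^2=f(0),\ y_1^2=f(1)\}.
\end{aligned}
$$

*Proof.* Let $\widehat W$ be the group generated by the signed permutations and the integer translations of $\mathbb C^n$. For $z\in\mathbb C^n$ put
$$
f_z(x)=\prod_j(x-\sin^2\pi z_j),\qquad y_0(z)=i^n\prod_j\sin\pi z_j,\qquad y_1(z)=\prod_j\cos\pi z_j .
$$
Then $y_0(z)^2=f_z(0)$ and $y_1(z)^2=f_z(1)$. The map $z\mapsto f_z$ is a bijection from $\mathbb C^n/\widehat W$ to the monic polynomials of degree $n$. The roots of $f_z$ are distinct exactly when $z_j\pm z_k\notin\mathbb Z$ for all $j\ne k$.

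The group $\widehat W$ multiplies $y_0$ and $y_1$ by characters $\chi_0$ and $\chi_1$. An element with $s$ sign changes and translation part $\lambda$ has
$$
\chi_0=(-1)^{s+\sum\lambda_j},\qquad \chi_1=(-1)^{\sum\lambda_j}.
$$
Thus $W(\widetilde D_n)=\ker\chi_0\cap\ker\chi_1$, with reflecting hyperplanes $z_j\pm z_k\in\mathbb Z$. Likewise $W(\widetilde B_n)=\ker\chi_1$, with the additional hyperplanes $z_j\in\mathbb Z$.

Since $(\chi_0,\chi_1)$ maps onto $\{\pm1\}^2$, the map $z\mapsto(f_z,y_0(z),y_1(z))$ takes the $\widetilde D_n$ hyperplane complement onto the third space.

Two points with the same image have the form $z$ and $wz$, with $w\in\widehat W$. If $\chi_0(w)=-1$, then $y_0(z)=0$, so some $z_j$ is an integer. The corresponding reflection fixes $z$ and has characters $(-1,1)$. If $\chi_1(w)=-1$, then some $z_j$ lies in $\frac12+\mathbb Z$, and the corresponding reflection fixes $z$ and has characters $(1,-1)$. We may therefore take $w\in W(\widetilde D_n)$.

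So the orbit space maps to the third space by a holomorphic bijection of complex manifolds, which is a homeomorphism. Type $\widetilde B_n$ is the same with $y_0$ omitted. For type $D_n$, use $f_z=\prod(x+z_j^2)$ and $y_0=\prod z_j$. ∎

For $f\in\mathrm{Poly}_n$ let $C_f=\{(x,y)\in\mathbb C^2:y^2=f(x)\}$, with involution $\iota(x,y)=(x,-y)$. This is a connected non-compact surface of finite type. Define
$$
\begin{aligned}
\mathcal C_n&=\{(f,p):p\in C_f\},\\
\mathcal M&=\{(f,p,q):p,q\in C_f,\ p\ne q\},\\
\mathcal X&=\{(f,p,q):p,q\in C_f,\ x(p)\ne x(q)\}.
\end{aligned}
$$
These are fibre bundles over $\mathrm{Poly}_n$. Indeed, for $f$ near $f_0$ there are compactly supported homeomorphisms of $\mathbb C$ that carry the roots of $f_0$ to those of $f$, depend continuously on $f$, and equal the identity at $f_0$. They lift to homeomorphisms $C_{f_0}\to C_f$ commuting with $\iota$.

Fix one curve $C=C_f$. The three fibres are $C$,
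$$
M=\{(p,q)\in C^2:p\ne q\},\qquad\text{and}\qquad X=M\setminus\Delta,
$$
where $\Delta=\{(p,q)\in M:q=\iota p\}$. The set $\Delta$ is a closed submanifold of $M$ of real codimension two. It is homeomorphic to $C$ minus $n$ points, so it is connected. Put
$$
G=\pi_1X,\qquad Q=\pi_1M,\qquad F=\ker(G\twoheadrightarrow Q).
$$
The group $G$ is finitely generated, because $X$ is an algebraic variety.

**Proposition 2.2.**

1. *$\pi_1\mathcal C_n\cong A(D_n)$.*
2. *$A(\widetilde D_n)$ embeds in $\pi_1\mathcal X$.*
3. *$\pi_1\mathcal X\cong G\rtimes\mathrm{Br}_n$.*

*Proof.* (1) Translating $x$ identifies $\mathcal C_n$ with the product of $\mathbb C$ and the first space of Lemma 2.1.

(2) Let $\lambda\in\mathbb C^*$ act by $(x,y)\mapsto(\lambda^2x,\lambda^ny)$ and $f(x)\mapsto\lambda^{2n}f(\lambda^{-2}x)$. The map $x(q)-x(p):\mathcal X\to\mathbb C^*$ is equivariant for a transitive action on $\mathbb C^*$, so it is a fibre bundle. Its fibre over $1$ is the product of $\mathbb C$ and the third space of Lemma 2.1. Now use $\pi_2\mathbb C^*=0$.

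(3) It suffices to give a section of $\mathcal X\to\mathrm{Poly}_n$. Let $w_j$ be the roots of $f$, and put $R=1+\max|w_j|$. Take $p$ and $q$ to be the points with $x=R$ and $x=R+1$, and with $y=x^{n/2}\prod_j(1-w_j/x)^{1/2}$, using principal square roots. ∎

The first projection $M\to C$ is a bundle with fibre $C\setminus\{p\}$. Hence $M$ is aspherical, and
$$
Q=N\rtimes P,\qquad N=\pi_1(C\setminus\{p\}),\quad P=\pi_1C, \tag{2.1}
$$
with $N$ and $P$ free of finite rank.

Let $Z$ be the universal cover of $M$, which is contractible. Let $\widetilde\Delta\subset Z$ be the preimage of $\Delta$, and put $\widetilde X=Z\setminus\widetilde\Delta$. Then $\widetilde X$ is connected and $\pi_1\widetilde X=F$.

## 3. The kernel is free

**Theorem 3.1.** *The space $\widetilde X$ is weakly homotopy equivalent to a graph. In particular $F$ is free.*

We will cover $\widetilde X$ by open sets, each contractible or homotopy equivalent to a circle, whose nerve is a two-dimensional CAT(0) complex.

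### 3.1. A product of two trees

Draw a star in $\mathbb C$ whose $n$ legs end at the roots of $f$. Topologically, $\mathbb C$ is this star with a half-infinite cylinder glued around it. The preimage of the star in $C$ is a graph with two vertices and $n$ edges, to which we give length 1. The involution $\iota$ exchanges the two vertices and reverses each edge.

The universal cover $S\cong\mathbb R^2$ of $C$ is therefore an $n$-valent tree $T$ with half-planes $\mathbb R\times[0,\infty)$ glued along lines, one on each side of each edge. Let $r:S\to T$ collapse the vertical rays.

Let $\Gamma$ be the group of all lifts to $S$ of the identity and of $\iota$. Call the lifts of the identity *even* and the lifts of $\iota$ *odd*. The map $r$ is $\Gamma$-equivariant, and $\Gamma$ acts simply transitively on the vertices of $T$. The stabiliser of an edge is generated by an odd involution, the half-turn about its midpoint.

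We use two kinds of chart on $S$.

* **Edge charts.** The preimage under $r$ of an open edge is a strip $(0,1)\times\mathbb R$, on which $r$ is the first projection. Elements of $\Gamma$ map strips to strips affinely. The half-turn is $(s,h)\mapsto(1-s,-h)$.
* **Vertex charts.** The preimage of the open unit ball about a vertex $a$ consists of $n$ half-strips $(-1,1)\times[0,\infty)$, arranged cyclically around $a$. Multiplying angles at $a$ by $2/n$ identifies it with a star-shaped open subset of $\mathbb R^2$. In this chart $r$ commutes with contraction towards $a$. We choose these charts $\Gamma$-equivariantly.

Let $\Sigma=T\times T$, and triangulate it by cutting each square along both diagonals. Its vertices are the *corners* and the *centres* of the squares. For $\gamma\in\Gamma$ put
$$
L_\gamma=\{(z,\gamma z):z\in S\}\subset S\times S,\qquad \ell_\gamma=\{(t,\gamma t):t\in T\}\subset\Sigma .
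$$
Then $\ell_\gamma=(r\times r)(L_\gamma)$ is a subcomplex of $\Sigma$ made of diagonals of squares.

For a simplex $\sigma$ of $\Sigma$, put $\Gamma_\sigma=\{\gamma:\sigma\subset\ell_\gamma\}$. Call $\sigma$ *even* if $\Gamma_\sigma$ contains an even element, and *odd* if it contains an odd element. The description of the action on $T$ gives the following.

* For a corner, $|\Gamma_\sigma|=1$.
* For a centre, $\Gamma_\sigma$ is empty or consists of one even and one odd element, one for each diagonal.
* For a half-diagonal, $|\Gamma_\sigma|\le1$.
* For a side of a square or a triangle, $\Gamma_\sigma$ is empty.

Links carry the angular metric. A vertex of a link is called even or odd if the corresponding edge is.

**Lemma 3.2.** *In the link of any vertex of $\Sigma$, every embedded cycle has length at least $2\pi$. Two distinct even vertices, or two distinct odd vertices, are at distance at least $\pi$. An even and an odd vertex are at distance at least $\pi/2$.*

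*Proof.* The link of a corner is a subdivision of the complete bipartite graph $K_{n,n}$ with edges of length $\pi/2$. The directions of the unique $\ell_\gamma$ through the corner are the midpoints of the edges of a perfect matching. Any two are at distance $\pi/4+\pi/2+\pi/4=\pi$.

The link of a centre is a 4-cycle with edges of length $\pi/2$. Either none of its vertices is even or odd, or they are alternately even and odd. ∎

Let $\operatorname{st}\sigma$ be the open star of $\sigma$, and put $O_\sigma=(r\times r)^{-1}(\operatorname{st}\sigma)$. The set $O_\sigma$ meets $L_\gamma$ only if $\gamma\in\Gamma_\sigma$.

**Lemma 3.3.** *For each $J\subset\Gamma_\sigma$, the space $O_\sigma\setminus\bigcup_{\gamma\in J}L_\gamma$ is homotopy equivalent to $(S^1)^J$. Its fundamental group has a basis consisting of meridians of the $L_\gamma$ with $\gamma\in J$.*

*Proof.* It suffices to identify $O_\sigma$ with an open subset of $\mathbb R^4$, star-shaped about $0$, in which the $L_\gamma$ with $\gamma\in\Gamma_\sigma$ are linear planes, transverse if there are two.

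If $\sigma$ is a corner $(a,b)$, then $\operatorname{st}\sigma=\{(s,t):d(s,a)+d(t,b)<1\}$. So $O_\sigma$ is star-shaped in the product of two vertex charts, and $L_\gamma$ is the diagonal.

If $\sigma$ is a side $e\times\{b\}$ and $m$ is the midpoint of $e$, then $\operatorname{st}\sigma=\{(s,t):d(s,m)+d(t,b)<\frac12\}$. So $O_\sigma$ is star-shaped in the product of an edge chart and a vertex chart. Sides $\{a\}\times e$ are symmetric.

Every other simplex contains a centre. Its open star is a convex subset of an open square, so $O_\sigma=\operatorname{st}\sigma\times\mathbb R^2$ is convex in a product of edge charts. The $L_\gamma$ with $\gamma\in\Gamma_\sigma$ are affine planes that meet it. If there are two, they have the form $\{(s,h,s,h)\}$ and $\{(s,h,1-s,-h)\}$, and they cross transversally in $O_\sigma$. ∎

Each $L_\gamma$ is the graph of a homeomorphism of $S\cong\mathbb R^2$. A loop in its complement therefore has a linking number $\operatorname{lk}_\gamma\in\mathbb Z$, which is $\pm1$ for a meridian.

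### 3.2. The nerve

The space $\widehat M=(S\times S)\setminus\bigcup_{\gamma\text{ even}}L_\gamma$ is a connected cover of $M$, so its universal cover is $Z$. A *piece over $\sigma$* is a connected component $V$ of the preimage of $O_\sigma\cap\widehat M$ in $Z$. Write $V^\circ=V\setminus\widetilde\Delta$.

By Lemma 3.3 and linking numbers, $O_\sigma\cap\widehat M$ is connected and $\pi_1$-injective in $\widehat M$. So $V$ is its universal cover. Hence $V^\circ$ is the cover of $O_\sigma\setminus\bigcup_{\gamma}L_\gamma\simeq(S^1)^{\Gamma_\sigma}$ that unwraps the even circle factor, if there is one, and nothing else. This gives two facts.

**(P1)** If $\sigma$ is not even, then $V\to O_\sigma$ is a homeomorphism.

**(P2)** If $\sigma$ is not odd, then $V^\circ$ is contractible. If $\sigma$ is odd, then $V^\circ\simeq S^1$. An inclusion $V_1^\circ\subset V_2^\circ$ between pieces over odd simplices $\sigma_1\supset\sigma_2$ is a homotopy equivalence.

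For the last assertion, both simplices lie in the same odd $\ell_\gamma$, and $\operatorname{lk}_\gamma$ identifies both fundamental groups with $\mathbb Z$.

Build a piecewise Euclidean 2-complex $K$ with one copy of $\sigma$ for each piece $V$ over $\sigma$. Its face over $\sigma'\subset\sigma$ is the simplex of the unique piece over $\sigma'$ that contains $V$. There is a projection $K\to\Sigma$, isometric on each simplex. Call a simplex of $K$ even or odd if its image is. Write $V_\kappa$ for the piece corresponding to a simplex $\kappa$ of $K$.

**Lemma 3.4.** *The complex $K$ is a CAT(0) simplicial complex. In the link of any vertex of $K$, distinct odd vertices are at distance at least $\pi$.*

*Proof.* **Simple connectivity.** The map $Z\to\Sigma$ lifts to $K$ as follows. If the image of $z$ lies in the interior of $\sigma$, use the copy of $\sigma$ given by the piece over $\sigma$ that contains $z$. Under this continuous map, the preimage of the open star of $\kappa$ is $V_\kappa$.

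The pieces are non-empty and path-connected. So $K$ is connected, and every edge loop of $K$ is homotopic to the image of a loop in $Z$ that runs through the corresponding pieces. Thus $K$ is simply connected.

**Links.** Let $v$ be a vertex of $K$. Its link maps to a link in $\Sigma$, taking edges isometrically to edges. By (P1), an edge of $K$ that is not even lies in exactly one triangle over each triangle containing its image. So the map of links is locally injective away from the even vertices.

Consequently, a non-backtracking path with no even vertex in its interior maps to a non-backtracking path. By Lemma 3.2, such a path, if non-trivial, has length at least $2\pi$ when its two ends have the same image. It has length at least $\pi$ when its ends are both even or both odd.

An embedded cycle in the link of $v$ with at most one even vertex therefore has length at least $2\pi$. A cycle with two or more even vertices is cut by them into at least two arcs, each of length at least $\pi$. So $K$ satisfies the link condition. It is simply connected and has finitely many isometry types of cells, so it is CAT(0) by [BH, II.5.4 and II.5.6].

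Now take a shortest path between distinct odd vertices of the link. If it contains no even vertex, its length is at least $\pi$ by the above. If it contains one, its length is at least $\pi/2+\pi/2$ by Lemma 3.2.

**Simpliciality.** The projection to $\Sigma$ is 1-Lipschitz, so edges of $K$ are geodesics and are determined by their endpoints. The link condition excludes two triangles with the same boundary. ∎

The set $O_\sigma$ is the intersection of the sets $O_a$ over the vertices $a$ of $\sigma$. Since $K$ is simplicial, we conclude the following.

**(P3)** The open sets $V_v^\circ$, for $v$ a vertex of $K$, cover $\widetilde X$. An intersection $V_{v_0}^\circ\cap\dots\cap V_{v_k}^\circ$ equals $V_\kappa^\circ$ if the $v_i$ span a simplex $\kappa$, and is empty otherwise.

### 3.3. Proof of Theorem 3.1

**Ordering the vertices.** Fix a vertex $o$ of $K$. The distances from $o$ to the vertices take only finitely many values in each bounded interval.

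To see this, cut a geodesic between two vertices at every vertex it meets. Each part is an edge or crosses a finite sequence of triangles. Unfold these triangles into the tiling of the plane by unit squares cut along both diagonals. The part becomes a straight segment with ends in $\frac12\mathbb Z^2$. So every distance between vertices is a sum of numbers $\frac12\sqrt m$ with $m$ a positive integer, which proves the claim.

We can therefore well-order the vertices of $K$ so that $u<v$ implies $d(o,u)\le d(o,v)$. Let $\Lambda(v)$ be the subgraph of the link of $v$ spanned by the directions to the neighbours $u<v$.

**The graph $\Lambda(v)$ is a forest with at most one odd vertex.** It is empty if $v=o$. Otherwise, let $\xi$ be the direction at $v$ of the geodesic to $o$.

Let $u<v$ be a neighbour of $v$. Since $d(o,u)\le d(o,v)$, the Euclidean comparison triangle for $o,v,u$ has an acute angle at $v$. By the CAT(0) inequality, the direction to $u$ is at distance less than $\pi/2$ from $\xi$.

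Any two vertices of $\Lambda(v)$ are thus at distance less than $\pi$, so at most one is odd by Lemma 3.4. Also, edges of the link have length at most $\pi/2$, so $\Lambda(v)$ lies in the open ball of radius $\pi$ about $\xi$. This ball is a tree, because the link has no cycle shorter than $2\pi$.

**Adding one open set at a time.** Put $\widetilde X_{<v}=\bigcup_{u<v}V_u^\circ$. By (P3), the intersection $\widetilde X_{<v}\cap V_v^\circ$ is covered by the sets $V_{uv}^\circ$ for neighbours $u<v$, and this cover has nerve $\Lambda(v)$. Its non-empty double intersections come from triangles, so they are contractible by (P2).

Since $\Lambda(v)$ is a forest, each component of $\widetilde X_{<v}\cap V_v^\circ$ is homotopy equivalent to the wedge of the sets $V^\circ_{uv}$ that it contains. By (P2), every component is contractible, with at most one exception. The inclusion of an exceptional component into $V_v^\circ$ is a homotopy equivalence.

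The union $\widetilde X_{<v}\cup V_v^\circ$ is the homotopy pushout along this intersection. If there is no exceptional component, it is obtained from $\widetilde X_{<v}$, up to homotopy, by adding a point or a circle together with one arc for each component. If there is an exceptional component, gluing $V_v^\circ$ along it does not change the homotopy type, and each other component adds an arc. In both cases only cells of dimension at most one are attached.

Transfinite induction now gives an increasing family of graphs with compatible weak equivalences to the spaces $\widetilde X_{<v}$. At limit stages, and at the end, take unions. This is valid because a compact subset of an increasing union of open sets lies in one of them. ∎

## 4. The group $G$ is residually 2

In this section all homology and cohomology has coefficients in $\mathbb F_2$.

**Theorem 4.1.** *The group $G=\pi_1X$ is residually 2.*

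For a finitely generated group $H$, put $H^{(0)}=H$, and let $H^{(k+1)}$ be generated by the squares of elements of $H^{(k)}$. These subgroups are characteristic and of 2-power index. Every normal subgroup of 2-power index contains one of them. The restriction $H^1(H^{(k)})\to H^1(H^{(k+1)})$ is zero.

### 4.1. A tower of covers of $M$

We begin with a standard lemma.

**Lemma 4.2.** *Let $H=N\rtimes P$, where $N$ and $P$ are any finitely generated groups such that $P$ acts on $H_1(N)$ through a 2-group. For each $j$, the subgroup $N^{(j)}\rtimes P^{(l)}$ is normal and of 2-power index in $H$ for all large $l$. In particular, if $N$ and $P$ are residually 2, so is $H$.*

*Proof.* The automorphisms of a finite 2-group that act trivially on its Frattini quotient form a 2-group. So $P$ acts on $N/N^{(j)}$ through a finite 2-group, and $P^{(l)}$ acts trivially for large $l$. The subgroup in question is then the kernel of $H\to(N/N^{(j)})\rtimes(P/P^{(l)})$. ∎

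Put $M_k=Z/Q^{(k)}$. Let $\Delta_k\subset M_k$ be the preimage of $\Delta$, and put $X_k=M_k\setminus\Delta_k$. Then $G_k=\pi_1X_k$ is the preimage of $Q^{(k)}$ in $G$. It contains $F$, and it is normal of 2-power index in $G$. All direct limits below are taken over $k$, along pull-back maps.

**Lemma 4.3.** *We have $\bigcap_kQ^{(k)}=1$, and $\varinjlim H^i(M_k)=0$ for all $i>0$.*

*Proof.* Use the decomposition (2.1). The group $P$ acts on $H_1(C\setminus\{p\})$ by point-pushing. It fixes the class of a small loop around $p$, and it acts trivially on the quotient $H_1(C)$ by that class. So it acts through a 2-group. Free groups are residually 2, and Lemma 4.2 gives the first assertion.

Since $M_k$ is aspherical, $H^i(M_k)=H^i(Q^{(k)})$. The second assertion is clear for $i=1$. It is also clear for $i\ge3$, because $Q$ has cohomological dimension at most two.

For $i=2$, fix $k$. By Lemma 4.2 there are $l$ and $k'$ with
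$$
Q^{(k)}\ \supset\ N^{(k)}\rtimes P^{(l)}\ \supset\ N^{(k+1)}\rtimes P^{(l)}\ \supset\ Q^{(k')}.
$$
As $N^{(j)}$ and $P^{(l)}$ are free, the Hochschild–Serre spectral sequence gives a natural isomorphism
$$
H^2(N^{(j)}\rtimes P^{(l)})\cong H^1\big(P^{(l)};H^1(N^{(j)})\big).
$$
Restriction along the middle inclusion is therefore zero on $H^2$. ∎

### 4.2. Smith theory

**Lemma 4.4.** *Let $Y_0\leftarrow Y_1\leftarrow\cdots$ be simplicial complexes of bounded dimension, with simplicial involutions $\tau$ and equivariant simplicial maps. Assume that every $\tau$-invariant simplex is fixed pointwise, and that $\varinjlim H^*(Y_k)$ is the cohomology of a point. Then the fixed sets satisfy*
$$
\varinjlim H^1(Y_k^\tau)=0,\qquad \dim\varinjlim H^0(Y_k^\tau)\le1.
$$

*Proof.* Let $I_k^*=(1+\tau)C^*(Y_k)$. This is the complex of invariant cochains that vanish on $Y_k^\tau$. There is a natural exact sequence
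$$
0\to I_k^*\to C^*(Y_k)\xrightarrow{\ (1+\tau,\ \mathrm{res})\ }I_k^*\oplus C^*(Y_k^\tau)\to0 .
$$
Take long exact sequences and pass to the direct limit. This gives exact sequences
$$
\varinjlim H^i(Y_k)\to\varinjlim H^i(I_k^*)\oplus\varinjlim H^i(Y_k^\tau)\to\varinjlim H^{i+1}(I_k^*).
$$
The last term vanishes for large $i$. By downward induction, the middle term vanishes for all $i\ge1$. For $i=0$ it is then a quotient of $\mathbb F_2$. ∎

**Lemma 4.5.**

1. *Any two distinct components of $\widetilde\Delta$ map to distinct components of $\Delta_k$ for all large $k$.*
2. *$\varinjlim H^1(\Delta_k)=0$.*

*Proof.* The involution $\tau(p,q)=(\iota q,\iota p)$ of $M$ has fixed set exactly $\Delta$. Triangulate $M$ equivariantly, so that invariant simplices are fixed pointwise, and lift the triangulation to all covers. The fixed set of a lift of $\tau$ to a cover is a union of components of the preimage of $\Delta$.

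For a component $\Omega$ of $\widetilde\Delta$, let $\tau_\Omega$ be the lift of $\tau$ to $Z$ that fixes $\Omega$ pointwise. Its square is a deck transformation with a fixed point, so $\tau_\Omega$ is an involution. Lemma 4.4, applied to the constant sequence $Y_k=Z$, shows that its fixed set is connected. Hence that fixed set is $\Omega$. Since $Q^{(k)}$ is characteristic in $Q$, the involution $\tau_\Omega$ descends to every $M_k$.

(1) If $\Omega\ne\Omega'$, then $\tau_\Omega\ne\tau_{\Omega'}$, so $\tau_\Omega\tau_{\Omega'}$ is a non-trivial element of $Q$. Suppose that $\Omega$ and $\Omega'$ have the same image in $M_k$. Then this element induces a deck transformation of $M_k$ with a fixed point, so it lies in $Q^{(k)}$. By Lemma 4.3, this fails for large $k$.

(2) The image $\Omega_k$ of $\Omega$ is a component of the fixed set of $\tau_\Omega$ on $M_k$. Restriction of cohomology to a component is surjective, so Lemmas 4.3 and 4.4 give $\varinjlim H^1(\Omega_k)=0$.

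Each $H^1(\Omega_k)$ is finite. Hence for each $k$ there is $k'$ such that $H^1(\Omega_k)\to H^1(\Omega_{k'})$ is zero. Since $\Delta$ is connected, $Q$ permutes the components of $\widetilde\Delta$ transitively. The same $k'$ therefore works for every component, and $H^1(\Delta_k)\to H^1(\Delta_{k'})$ is zero. ∎

### 4.3. Constructing finite quotients

**Lemma 4.6.**

1. *$\varinjlim H^2(G_k)=0$.*
2. *Every non-zero element of $H_1(F)$ has non-zero image in $H_1(G_k)$ for all large $k$.*

*Proof.* The Thom isomorphism for $\Delta_k\subset M_k$ gives exact sequences, compatible with the covering maps,
$$
H^1(X_k)\xrightarrow{\ \partial\ }H^0(\Delta_k)\to H^2(M_k)\to H^2(X_k)\to H^1(\Delta_k).
$$
The value of $\partial\alpha$ on a component of $\Delta_k$ is the value of $\alpha$ on a meridian of that component.

(1) Lemmas 4.3 and 4.5(2) give $\varinjlim H^2(X_k)=0$. The group $H^2(G_k)$ injects naturally into $H^2(X_k)$.

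(2) Since $Z$ is contractible,
$$
H_1(F)=H_1(\widetilde X)\cong H_2(Z,\widetilde X)\cong H_0(\widetilde\Delta).
$$
So a non-zero class $c$ is the sum of the meridians of distinct components $\Omega^1,\dots,\Omega^s$, with $s\geq 1$.

By Lemma 4.5(1), choose $k$ so that these components have distinct images in $\Delta_k$. Let $u\in H^0(\Delta_k)$ be the indicator function of the image of $\Omega^1$. By Lemma 4.3, the image of $u$ in $H^2(M_k)$ dies in $H^2(M_{k'})$ for all large $k'$. The pull-back of $u$ is then $\partial\alpha$ for some $\alpha\in H^1(X_{k'})$, and $\alpha(c)=1$. ∎

**Lemma 4.7.** *Let $F'$ be a finitely generated free factor of $F$, and let $U$ be a finite 2-group. Every homomorphism $\varphi:F'\to U$ extends to $G_k$ for all large $k$.*

*Proof.* The finite group $H_1(F')$ injects into $H_1(F)$. By Lemma 4.6(2), it injects into $H_1(G_k)$ for large $k$. This proves the case $|U|=2$.

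In general we use induction on $|U|$. Let $U_0\le U$ be central of order two. By induction, $\varphi$ modulo $U_0$ extends to a homomorphism $\bar\psi:G_k\to U/U_0$. The obstruction to lifting $\bar\psi$ to $U$ lies in $H^2(G_k)$. By Lemma 4.6(1), it vanishes after increasing $k$, so there is a lift $\psi:G_k\to U$.

On $F'$ we have $\varphi=\psi\chi$ for a homomorphism $\chi:F'\to U_0$. After increasing $k$ again, $\chi$ extends to $G_k$. Then $\psi\chi$ is a homomorphism that extends $\varphi$. ∎

*Proof of Theorem 4.1.* Let $1\ne g\in G$. If $g\notin F$, then $g$ survives in some $Q/Q^{(k)}$ by Lemma 4.3.

Suppose $g\in F$. By Theorem 3.1, $F$ is free, so $g$ lies in a finitely generated free factor $F'$. Choose a homomorphism from $F'$ to a finite 2-group $U$ that does not kill $g$. By Lemma 4.7, extend it to $\psi:G_k\to U$.

The kernel of $\psi$ contains $(G_k)^{(j)}$ for some $j$. This subgroup is normal of 2-power index in $G$, and it does not contain $g$. ∎

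## 5. Proofs of Theorems A and B

Let $\mathrm{PBr}_n$ be the pure braid group. Recall that forgetting a strand expresses $\mathrm{PBr}_n$ as the semidirect product of a free normal subgroup and $\mathrm{PBr}_{n-1}$, with trivial action on the homology of the free group. So $\mathrm{PBr}_n$ is normally poly-free. By Lemma 4.2 and induction, it is residually 2.

*Proof of Theorem A.* By Proposition 2.2, $A(\widetilde D_n)$ embeds in $G\rtimes\mathrm{Br}_n$. Let $P'\le\mathrm{PBr}_n$ be the kernel of the action on the finite group $H_1(G;\mathbb F_2)$. Then $G\rtimes P'$ has finite index in $G\rtimes\mathrm{Br}_n$. It is residually 2 by Theorem 4.1 and Lemma 4.2. Intersect it with $A(\widetilde D_n)$. ∎

*Proof of Theorem B.* The maps $\mathcal X\to\mathcal M\to\mathcal C_n\to\mathrm{Poly}_n$ induce surjections
$$
\pi_1\mathcal X\to\pi_1\mathcal M\to\pi_1\mathcal C_n\to\mathrm{Br}_n .
$$
Since $\mathrm{Poly}_n$ is aspherical, the kernels of the maps from the first three groups to $\mathrm{Br}_n$ are $G$, $Q$ and $P$. The kernels of the three displayed arrows are therefore $F$, $N$ and $P$. These are free by Theorem 3.1 and (2.1).

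Regard $A$ as a subgroup of $\pi_1\mathcal X$. Let $A_i$ be the intersection of $A$ with the kernel of the composite of the first $i$ arrows. Subgroups of free groups are free, so this is the required series.

The preimage of $\mathrm{PBr}_n$ in $A$ has finite index and is normally poly-free, which proves (1).

Brück, Kielak and Wu proved the stated form of the Farrell–Jones conjecture for all normally poly-free groups, with free quotients of infinite rank allowed [BKW, Theorem A]. This form passes to overgroups of finite index [BKW, Theorem 1.1(1)]. This proves (2).

Free groups and braid groups are left-orderable [De], and left-orderability is preserved by subgroups and extensions. This proves (3). ∎

## 6. Proof of Theorem C

In type $\widetilde B_n$ there is one pole of order two and one puncture. We replace the puncture by two parallel strands.

Let $\mathrm{Poly}_n^*=\{f\in\mathrm{Poly}_n:f(0)\ne0\}$. The product $\mathbb C\times\mathrm{Poly}_n^*$ is the cover of $\mathrm{Poly}_{n+1}$ in which one root is marked. So $\mathrm{Poly}_n^*$ is aspherical, and $f\mapsto xf$ embeds its fundamental group in $\mathrm{Br}_{n+1}$. Put
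$$
\mathcal B=\{(f,p):f\in\mathrm{Poly}_n^*,\ p\in C_f,\ x(p)\ne0\}.
$$
As in Proposition 2.2, the map $x(p):\mathcal B\to\mathbb C^*$ is a fibre bundle. Its fibre over $1$ is the second space of Lemma 2.1. So $A(\widetilde B_n)$ embeds in $\pi_1\mathcal B$.

Let $\varepsilon=\varepsilon(f)$ be one third of the smallest absolute value of a root of $f$. Let $\mathcal B'\subset\mathcal B$ be defined by $|x(p)|>2\varepsilon$. Both spaces are bundles over $\mathrm{Poly}_n^*$. The fibre of $\mathcal B$ is $C_f$ minus two points, and the fibre of $\mathcal B'$ is $C_f$ minus two closed discs about those points. Hence $\pi_1\mathcal B'\cong\pi_1\mathcal B$.

Define $c:\mathrm{Poly}_n^*\to\mathrm{Poly}_{n+2}$ by $c(f)=(x^2-\varepsilon^2)f$. It is covered by the map
$$
j:\mathcal B'\to\mathcal C_{n+2},\qquad
j\big(f,(x,y)\big)=\Big(c(f),\ \big(x,\ xy\sqrt{1-\varepsilon^2/x^2}\,\big)\Big),
$$
where the square root is the principal one. We show that $j$ is $\pi_1$-injective on the base and on the fibre.

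**The base.** Every braid in the image of $c_*$ has two distinguished strands, at $\pm\varepsilon$. Deleting one of them recovers the embedding $\pi_1\mathrm{Poly}_n^*\to\mathrm{Br}_{n+1}$. So $c_*$ is injective.

**The fibre.** The map $j$ identifies the fibre of $\mathcal B'$ over $f$ with the complement of $\{|x|\le2\varepsilon\}$ in $C_{c(f)}$. The removed set is a double cover of a disc branched at two points, so it is an annulus. The complement is connected, and its two boundary circles are $\pi_1$-injective in its closure. By van Kampen's theorem, $\pi_1C_{c(f)}$ is an HNN extension of the fundamental group of the complement. So that group injects.

Both base spaces are aspherical. Comparing the two short exact sequences of fundamental groups shows that $j_*$ is injective. Hence
$$
A(\widetilde B_n)\hookrightarrow\pi_1\mathcal B'\hookrightarrow\pi_1\mathcal C_{n+2}\cong A(D_{n+2}).
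$$
The last group is linear [CW, Di]. Finitely generated linear groups are residually finite by Mal'cev's theorem. ∎

**Remark.** An embedding obtained by replacing the puncture with a *single* strand was asserted in [R1, Proposition 4.1]; see also the corrigendum to that paper. That map is not injective. Seen from the moving pole, a single strand is a cone point of order two, so the square of a loop around the puncture is killed. The normal closure of this square in the fibre group is a non-abelian free group, and its commutator subgroup lies in $A(\widetilde B_n)$.
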